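\documentclass[oneside,english]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\title{A subshift of finite type whose unique Gibbs measure is not Bernoulli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ZD}{{\mathbb{Z}^d}}
\newcommand{\htop}{h_{\mathit{top}}}
\newcommand{\T}{\mathfrak{T}}

\begin{document}

\begin{abstract}
A Markov random field which is the only Gibbs measure for its
conditional probabilities has a trivial tail. Van den Berg and Steif
asked whether such a field must be a finitary factor of an i.i.d.\
process.

We show that it need not be a factor of an i.i.d.\ process at all.
For every $d\ge 2$ we construct a $\ZD$ subshift of finite type whose
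Gibbs (homoclinic) relation has exactly one invariant probability
measure. This measure is the unique measure of maximal entropy, and
it is $K$ but not Bernoulli. We also obtain, for each $h>0$,
infinitely many pairwise non-isomorphic Markov random fields on
$\ZZ^2$ of entropy $h$, none of which has a phase transition. All
these fields have hard constraints.
\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Lanford and Ruelle, a measure of maximal entropy on
a subshift of finite type (SFT) is a Gibbs measure. One says that
there is no phase transition if the Gibbs measure is unique, among
all probability measures and not only the shift-invariant ones. This
paper asks how much uniqueness says about the measure as a dynamical
system.

Two opposite kinds of behavior appear in Meyerovitch's study
\cite{meyerovitch} of subshifts which are not of finite type. A
$\beta$-shift has a single Gibbs measure, and this measure is known
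to be Bernoulli. A Kalikow-type subshift may carry a Gibbs measure
which is $K$ but not Bernoulli, but the examples there have
uncountably many Gibbs measures. We show that in dimension two or
more, uniqueness and failure of the Bernoulli property can occur
together, and can do so for an SFT.

For Markov random fields the problem goes back to van den Berg and
Steif \cite{berg_steif}. They showed that a phase transition is an
obstruction to being a finitary factor of an i.i.d.\ process, and
that for the ferromagnetic Ising model it is the only one. They asked
whether a Markov random field which is determined by its conditional
probabilities is always such a factor. The question is also in
Boyle's list of open problems \cite[Section 18]{boyle}. Spinka
\cite{spinka} gave a positive answer under quantitative hypotheses
such as exponential weak spatial mixing. In the other direction,
Hoffman \cite{hoffman_K,hoffman_family} constructed Markov random
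fields which are $K$ but not Bernoulli, and non-isomorphic ones of
equal entropy. The $K$ property amounts to tail triviality of the
given field \cite{hollander_steif}, and it does not exclude other
fields with the same conditional probabilities. To our knowledge the
question has remained open. Theorem \ref{thm:main} gives a negative
answer, even with the word ``finitary'' removed.

The example is built on a rigid hierarchical grid. Each cell of the
grid, at each level, may be displaced by one lattice unit. These
displacements add up like a random walk, so a distant boundary
condition cannot fix the position of the grid. A ``scenery'' is
carried along the columns. It is integrated when it enters a certain
square and differentiated when it leaves. The constants of
integration make every finite piece of the scenery uniformly
distributed, whatever the boundary condition. Along a line, however,
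there are few of these constants, and so two distant lines still
share information at a positive rate. A Bernoulli system cannot do
this.

Several ingredients are borrowed. Random displacements at all levels
of a hierarchy come from Ornstein's example \cite{ornstein}, a
scenery seen through a cocycle from Kalikow's \cite{kalikow}, and the
linear rule from Ledrappier's \cite{ledrappier}. The grid is enforced
by Mozes' theorem, as in \cite{hochman_meyerovitch}. The proof of
shift-invariance is in the spirit of Mermin--Wagner arguments such as
\cite{richthammer}.

Section \ref{sec:prelim} contains definitions, and an isomorphism
invariant which measures the information shared by distant lines. In
Section \ref{sec:main} we state the results and reduce them to a
proposition about one family of subshifts. These subshifts are
constructed in Section \ref{sec:construction}. Section
\ref{sec:unique} shows that each has a unique Gibbs measure, and
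Section \ref{sec:info} shows that this measure is not Bernoulli.

\section{\label{sec:prelim}Preliminaries and definitions}

For $v\in\ZD$ let $|v|$ be the supremum norm, and let
$B_r=\{v:|v|\le r\}$. The shift is $(T^vx)_u=x_{u+v}$. Intervals and
rectangles are sets of lattice points.

\subsection{The Gibbs relation and Markov random fields}
Let $X\subset S^{\ZD}$ be a subshift. Its \emph{Gibbs relation}
$\T=\T_X$ consists of the pairs of points of $X$ which differ at
finitely many sites. A \emph{holonomy} is a Borel bijection between
Borel subsets of $X$ whose graph lies in $\T$. A \emph{Gibbs measure}
is a probability measure on $X$ which is $\T$-invariant, that is,
preserved by every holonomy. This is the definition of
\cite{meyerovitch} for the potential $0$. Shift-invariance is not
assumed.

For finite $\Lambda\subset\ZD$ let $\gamma_\Lambda(\cdot\mid x)$ be
the uniform distribution on the points of $X$ which agree with $x$
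outside $\Lambda$. A measure is Gibbs if and only if these kernels
are its conditional distributions. When $X$ is an SFT, the pattern
produced on $\Lambda$ depends only on the values of $x$ within
bounded distance of $\Lambda$. The Gibbs measures are then the Markov
random fields with the conditional probabilities $\gamma$. Every weak
limit of measures $\gamma_{B_n}(\cdot\mid x^{(n)})$ is Gibbs, so a
non-empty SFT has a Gibbs measure. Extremal Gibbs measures have a
trivial tail. See \cite{georgii} for these facts.

\subsection{Information shared by distant lines}
Consider a $\ZZ^2$-action $T$ preserving a probability measure $\mu$.
For a measurable function $\xi$ with finitely many values and
$F\subset\ZZ^2$, write $\xi_F=(\xi\circ T^v)_{v\in F}$. Put
$$L_N=[-4N,4N]\times\{0\},\qquad L_N'=L_N+(0,N),$$
and define
$$\iota(\xi)=\limsup_{N\to\infty}\frac1N I(\xi_{L_N};\xi_{L_N'}),
\qquad \iota(\mu)=\sup_\xi\iota(\xi).$$
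Here $I$ is mutual information, and $H$ will denote Shannon entropy.

\begin{lem}\label{lem:iota}
The number $\iota(\mu)$ does not increase when passing to a factor.
It is zero for an i.i.d.\ process, and finite for a shift-invariant
Markov random field with finite alphabet and finite range.
\end{lem}
\begin{proof}
The first statement is clear. For any two functions $\xi,\zeta$,
$$I(\xi_{L_N};\xi_{L_N'})\le I(\zeta_{L_N};\zeta_{L_N'})
+2|L_N|\,H(\xi\mid\zeta),$$
so $\iota(\xi)\le\iota(\zeta)+16H(\xi\mid\zeta)$. For a random field
it therefore suffices to take the supremum over functions $\zeta$ of
finitely many coordinates. In the i.i.d.\ case $\zeta_{L_N}$ and
$\zeta_{L_N'}$ are independent for large $N$. In the Markov case they
are, for large $N$, conditionally independent given the field on the
boundary of the $N/2$-neighborhood of $L_N$. This boundary has at
most $CN$ sites, where $C$ depends only on the range. Hence
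$\iota(\zeta)\le C\log|S|$.
\end{proof}

\subsection{Substitutions}
A $b\times b$ substitution is a map
$\sigma:\Sigma\to\Sigma^{[0,b)^2}$. Its subshift
$W\subset\Sigma^{\ZZ^2}$ consists of the points all of whose finite
patterns occur in blocks $\sigma^n(q)$. Each $w\in W$ can be written
as $T^u\sigma(w')$ with $u\in[0,b)^2$ and $w'\in W$. If $u$ and $w'$
are always unique, $\sigma$ has \emph{unique derivation}. We use the
following result in the form stated in \cite{hochman_meyerovitch}.

\begin{thm*}\textbf{(Mozes \cite{mozes})}
If $\sigma$ has unique derivation, there are a $\ZZ^2$ SFT $X$ and a
one-block factor map $X\to W$ which is injective on a set of full
measure for every shift-invariant measure on $X$.
\end{thm*}

In particular, if $W$ is uniquely ergodic then so is $X$.

\section{\label{sec:main}Uniqueness of Gibbs measures and the Bernoulli property}

Recall the classical theorem, in the case of the potential $0$:

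\begin{thm*}\textbf{(Lanford--Ruelle \cite{lanford_ruelle})}
Every measure of maximal entropy on an SFT is a Gibbs measure.
\end{thm*}

Suppose that an SFT $Y$ has only one Gibbs measure $\mu$. Then $\mu$
is shift-invariant and is the unique measure of maximal entropy. It
has a trivial tail, so it is $K$. By compactness,
$\gamma_{B_n}(\cdot\mid y)\to\mu$ uniformly in the boundary condition
$y\in Y$. For $d=1$ such a measure is a mixing Markov chain, and
hence Bernoulli. This last conclusion fails in every other dimension:

\begin{thm}\label{thm:main}
For every $d\ge2$ there is a nearest-neighbor SFT
$Y\subset S^{\ZD}$ which has exactly one Gibbs measure, and this
measure is not a factor of any i.i.d.\ process.
\end{thm}

Nor does entropy classify the fields without a phase transition:

\begin{thm}\label{thm:family}
For every $h>0$ there are infinitely many pairwise non-isomorphic
shift-invariant Markov random fields on $\ZZ^2$, with finite
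alphabets and entropy $h$, each of which is the only random field
with its conditional probabilities.
\end{thm}

Both theorems follow from the next proposition, whose proof occupies
the remaining sections.

\begin{prop}\label{prop:main}
There is a constant $C$ with the following property. For all integers
$A\ge10$ and $m\ge2$ there is a $\ZZ^2$ SFT $Y=Y_{A,m}$ such that:
\begin{enumerate}
\item $\htop(Y)\le\log(Cm^5)/(A-2)^2$;
\item $Y$ has exactly one Gibbs measure $\mu=\mu_{A,m}$;
\item $\iota(\mu)\ge\left(\frac12\log m-2\log75\right)/A$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $A=10$ and $m=2^{30}$. Then $\iota(\mu)>0$, so by Lemma
\ref{lem:iota} $\mu$ is not a factor of an i.i.d.\ process. A higher
block recoding makes $Y$ nearest-neighbor and preserves the Gibbs
relation. This settles $d=2$.

For $d>2$, consider the configurations whose restriction to each
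plane $\ZZ^2\times\{u\}$ lies in $Y$. Under a Gibbs measure for this
SFT, the conditional law of one plane given the others is almost
surely a Gibbs measure for $Y$, and so equals $\mu$. Thus the only
Gibbs measure is the product of copies of $\mu$. If it were a factor
of an i.i.d.\ process on $\ZD$, we could group the i.i.d.\ variables
by their first two coordinates and obtain $\mu$ as a factor of an
i.i.d.\ process on $\ZZ^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:family}]
Take $m=2^{\lceil A^{3/2}\rceil}$ and let $A\to\infty$. The entropy
of $\mu_{A,m}$ tends to $0$, and $\iota(\mu_{A,m})\to\infty$. For
large $A$, multiply $\mu_{A,m}$ by a finite-valued i.i.d.\ field so
that the total entropy is $h$. The product is a Markov random field,
and conditioning on each component in turn shows that it is the only
field with its conditional probabilities. By Lemma \ref{lem:iota} its
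invariant $\iota$ is finite and at least $\iota(\mu_{A,m})$. So
$\iota$ takes infinitely many values on these fields.
\end{proof}

\section{\label{sec:construction}A Kalikow-type subshift of finite type}

Fix $A$ and $m$, and let $G=\ZZ/m\ZZ$. We first define an SFT $Z$
with three layers: a grid, labels and a scenery. The subshift $Y$ is
then obtained by drawing the points of $Z$ on a deformed lattice.

\subsection{The grid}
Consider symbols
$q=(a,a',c,f)\in\{1,\ldots,4\}^2\times\{0,\ldots,4\}\times\{0,1\}$.
Define a $5\times5$ substitution by
$$\sigma(q)_{(\delta,\delta')}=\begin{cases}
(\delta,\delta',\delta,1) & \delta\ne0,\ \delta'\ne0,\\
(\delta,a',c,0) & \delta\ne0,\ \delta'=0,\\
(a,\delta',0,0) & \delta=0,\ \delta'\ne0,\\
q & \delta=\delta'=0.
\end{cases}$$
Let $\Sigma$ be the set of symbols which occur in the iterates of
$\sigma$ on $(1,1,1,1)$, and let $W$ be the corresponding subshift.
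For every symbol of $\Sigma$, $f=1$ implies $c=a$.

The substitution has unique derivation. Indeed, given two
decompositions of a point into blocks, choose a site whose position
$(\delta,\delta')$ in its block has non-zero coordinates in both. The
symbol at this site determines the position, so the two offsets
agree. Also, $q$ can be read from the corner of $\sigma(q)$.

By repeated derivation, each $w\in W$ has an \emph{address} $\omega$,
a pair of $5$-adic integers, such that $v+\omega \bmod 5^n$ is the
position of the site $v$ in its block of side $5^n$. The address of
$T^uw$ is $\omega+u$. For a $5$-adic integer $\alpha$ write
$\alpha_k$ for its digits, and $\lambda(\alpha)$ for the least $k$
with $\alpha_k\ne0$, with $\lambda(0)=\infty$. If
$(\alpha,\alpha')=v+\omega$, then the symbol $w_v$ satisfies
\begin{equation}\label{eq:symbol}
\begin{aligned}
&a=\alpha_{\lambda(\alpha)} &&\text{if }\alpha\ne0,\\
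&a'=\alpha'_{\lambda(\alpha')},\quad c=\alpha_{\lambda(\alpha')}
 &&\text{if }\alpha'\ne0,\\
&f=1\iff\lambda(\alpha)=\lambda(\alpha')
 &&\text{if }(\alpha,\alpha')\ne(0,0).
\end{aligned}
\end{equation}
In every point of $W$, $a$ is constant on columns and $a'$ is
constant on rows, because this is so in every block.

Under a shift-invariant measure the address has the Haar
distribution. Almost surely neither of its coordinates is an ordinary
integer, and then it determines $w$ by \eqref{eq:symbol}. So $W$ is
uniquely ergodic. Let $X$ be the uniquely ergodic SFT supplied by
Mozes' theorem. Its points will be called \emph{grids}, and we attach
to a grid the symbols and the address of its image in $W$.

A column with $a=1$ is a \emph{vertical cut}, of level
$\lambda(\alpha)$. A row with $a'=1$ is a \emph{horizontal cut}, of
level $\lambda(\alpha')$. A site with $a=a'=f=1$ is a \emph{node}.
For finite $k$, the cuts of level $k$ are the lines with coordinate
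$5^k \bmod 5^{k+1}$, and the nodes on them are exactly the points
where two cuts of level $k$ cross.

A \emph{cell} of level $k<\infty$ is a square of $5^{k+1}\times
5^{k+1}$ sites whose lower left site is a node of level $k$. In every
grid, the cells of each level partition $\ZZ^2$. The \emph{core} of
such a cell is its lower left $5^k\times5^k$ square. The cores of
level $k$ cover exactly the sites with $\alpha_k=\alpha'_k=1$. Since
cores are $5$-adic squares, any two are nested or disjoint.

Call a grid \emph{good} if every finite set lies in a core. Almost
every grid is good, since almost surely the digit pairs of $\omega$
at positions $k$ and $k-1$ are $(1,1)$ and $(2,2)$ for infinitely
many $k$. In a good grid every row and column meets a core, so every
cut has finite level.

\subsection{Labels}
A \emph{label} is a pair $\ell=(\varepsilon,\eta)\in\{0,1\}^2\times
G$. Each site on a vertical cut carries two labels $\ell^W,\ell^E$,
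and each site on a horizontal cut carries two labels $\ell^S,\ell^N$.
At a site $v$ which is not a node we require that $\ell^W,\ell^E$, if
present, are the same as at $v-e_2$, and that $\ell^S,\ell^N$, if
present, are the same as at $v-e_1$. At a node $v$ we require
\begin{equation}\label{eq:node}
\begin{aligned}
\ell^E(v)&=\ell^N(v), & \ell^W(v)&=\ell^N(v-e_1),\\
\ell^S(v)&=\ell^E(v-e_2), & \ell^W(v-e_2)&=\ell^S(v-e_1).
\end{aligned}
\end{equation}
On the cuts of finite level, these rules say exactly that each cell
$Q$ has one label $(\varepsilon_Q,\eta_Q)$. It is displayed as
$\ell^E$ on the first column of $Q$, as $\ell^N$ on its first row, as
$\ell^W$ just to the right of $Q$, and as $\ell^S$ just above $Q$.
The label of any one cell can be changed without violating the rules.

Define \emph{jumps} $J_1(v),J_2(v)\in\{-1,0,1\}^2$ as follows:
$J_1(v)=\varepsilon^E(v)-\varepsilon^W(v)$ on vertical cuts,
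$J_2(v)=\varepsilon^N(v)-\varepsilon^S(v)$ on horizontal cuts, and
each is zero elsewhere. Then
\begin{equation}\label{eq:closed}
J_1(v-e_2)+J_2(v)=J_2(v-e_1)+J_1(v)\qquad\text{for all }v.
\end{equation}
This is immediate if $v$ is not a node. At a node, both sides equal
$\varepsilon^E(v)-\varepsilon^W(v-e_2)$ by \eqref{eq:node}.

\subsection{The scenery}
Each site also carries a value $g(v)\in G$. Suppose the symbol at $v$
has $c=1$ and $a'\in\{1,2\}$. Put $(p,p')=(v,v-e_2)$ if $a'=1$, and
$(p,p')=(v-e_2,v)$ if $a'=2$. We require
\begin{equation}\label{eq:rule}
g(p')=\begin{cases}
g(p)-g(p-e_1) & \text{if } f=0 \text{ at } v,\\
g(p)-\eta^E(v) & \text{if } f=1 \text{ at } v.
\end{cases}
\end{equation}
In the second case $a=c=1$, so $\eta^E(v)$ is defined. At every other
site we require $g(v)=g(v-e_2)$. These rules do not involve
$\varepsilon$.

Let $Z$ be the SFT of grids with labels and scenery obeying all the
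rules above. It is non-empty, since the labels and the scenery may be
taken to be zero. Its alphabet has at most $Cm^5$ symbols, for an
absolute constant $C$.

Fix a good grid. For a core $R$, let $I_R$ be its interval of
columns, $\eta_R$ the $\eta$-label of its cell, and $R^+$ the
smallest core which strictly contains it.

\begin{lem}\label{lem:scenery}
Given the labels, $g$ obeys the rules if and only if there are words
$s_R\in G^{I_R}$, one for each core, with the following two
properties. First, $g(i,j)=s_R(i)$ where $R$ is the smallest core
containing $(i,j)$. Second,
\begin{equation}\label{eq:diff}
s_{R^+}(i)=s_R(i)-s_R(i-1)\qquad(i\in I_R),
\end{equation}
where by convention $s_R(\min I_R-1)=\eta_R$.
\end{lem}
\begin{proof}
Consider a step from $v-e_2$ to $v$, and let $k=\lambda(\alpha')$ at
$v$. The digits of $\alpha'$ below position $k$ change from $4$ to
$0$, the digit at $k$ increases by one, and the others are unchanged.
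So the step enters or leaves at most one core $R$, of level $k$. It
enters one exactly when $c=1,a'=1$, and leaves one exactly when
$c=1,a'=2$. In both cases the smallest core containing $p$ is $R$,
and the smallest core containing $p'$ is $R^+$. Also, $f=1$ exactly
in the first column of $R$, where $\eta^E(v)=\eta_R$. Hence a family
of words satisfying \eqref{eq:diff} defines a solution.

Conversely, let $g$ be a solution, and let $s_R$ be its restriction
to the bottom row of $R$. We show by induction on the level of $R$
that $g(i,j)=s_R(i)$ at all sites whose smallest core is $R$. Go up a
column of $R$. By induction, each smaller core that we cross has
equal top and bottom rows. By \eqref{eq:rule}, the value of $g$ just
above that core equals the value just below it. Outside the smaller
cores $g$ does not change. This proves the claim, and \eqref{eq:diff}
is now \eqref{eq:rule}.
\end{proof}

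Read from left to right, \eqref{eq:diff} determines $s_R$ from
$s_{R^+}$ and the ``constant of integration'' $\eta_R$.

For the given grid, the admissible pairs $\big((\eta_Q)_Q,g\big)$
form a compact abelian group $\mathcal K$. Say that an element is
\emph{finitely supported} if $\eta$ and $g$ have only finitely many
non-zero values.

\begin{lem}\label{lem:dense}
For a good grid:
\begin{enumerate}
\item the finitely supported elements are dense in $\mathcal K$;
\item for any sites $v_1,\ldots,v_n$ in distinct columns, the
homomorphism $\mathcal K\to G^n$ which records
$g(v_1),\ldots,g(v_n)$ is onto.
\end{enumerate}
\end{lem}
\begin{proof}
For a core $R$ and $t\in G$, define $\kappa_{R,t}\in\mathcal K$ as
follows. Put $\eta_R=t$ and all other $\eta$-labels $0$. Put
$s_R\equiv t$, and $s_{R'}\equiv0$ for $R'\not\subset R$. Define the
words of the cores inside $R$ by \eqref{eq:diff}. This element is
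finitely supported, because $g$ vanishes outside $R$.

Fix a core $R_0$, write $I_{R_0}=[i_0,i_0+M)$, and let
$R_{k+1}=R_k^+$. Let $\nabla h(i)=h(i)-h(i-1)$. The map
$$h\mapsto\big(\nabla^rh(i_0+r)\big)_{0\le r<M}$$
is an isomorphism from $G^{I_{R_0}}$ to $G^M$. For $1\le k\le M$, let
$h$ be the restriction to $I_{R_0}$ of the word $s_{R_1}$ of
$\kappa_{R_k,t}$. By \eqref{eq:diff}, $\nabla^{k-1}h\equiv t$
wherever it is defined. So coordinate $k-1$ of the image of $h$ is
$t$, and all later coordinates are $0$. By triangularity, a suitable
sum of the elements $\kappa_{R_k,t}$ gives any prescribed word as the
restriction of $s_{R_1}$ to $I_{R_0}$. In such a sum $\eta_R=0$ for
all $R\subset R_0$.

Adding elements $\kappa_{R,t}$ with $R\subset R_0$, we can also
prescribe these labels $\eta_R$, without changing $s_{R_1}$. Together
these data determine $g$ on $R_0$. Since $R_0$ can be chosen to
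contain any given finite set, this proves (1).

For (2), choose $R_0$ containing the given sites and keep $\eta_R=0$
for $R\subset R_0$. For $(i,j)\in R_0$, the difference
$g(i,j)-s_{R_1}(i)$ is then a function of the values $s_{R_1}(i')$
with $i_0\le i'<i$. So the values $g(v_1),\ldots,g(v_n)$ can be
prescribed one at a time, from left to right.
\end{proof}

\subsection{The deformed lattice}
A \emph{position map} for $z\in Z$ is a map $P:\ZZ^2\to\ZZ^2$ with
$$P(v)-P(v-e_i)=Ae_i+J_i(v)\qquad(i=1,2).$$
By \eqref{eq:closed} it exists, and it is unique up to an additive
constant. Summing along a lattice path gives
\begin{equation}\label{eq:lip}
(A-2)|v-v'|\le|P(v)-P(v')|\le(A+2)|v-v'|.
\end{equation}
Every site $p$ is within distance $A$ of the image of $P$. Indeed, if
a coordinate of $p-P(v)$ exceeds $A$ in absolute value, then one step
of $v$ in that direction decreases the $\ell^1$ distance to $p$.

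The \emph{drawing} of $(z,P)$ is the configuration $y$ which has the
symbol $z_v$ at $P(v)$, and a new blank symbol at all other sites.
The sites $P(v)$ are its \emph{marks}. Let $Y=Y_{A,m}$ be the set of
all drawings.

In a drawing, the map $P(v)\mapsto P(v-e_i)$ is given by the local
formula
$$\tau_i(p)=p-Ae_i-J_i(y_p).$$
So for $y\in Y$ and a mark $o$ of $y$, there is a unique pair $(z,P)$
with drawing $y$ and $P(0)=o$. We call $z$ the \emph{reading of $y$
from $o$}.

\begin{lem}\label{lem:sft}
$Y$ is an SFT, and $\htop(Y)\le\log(Cm^5)/(A-2)^2$.
\end{lem}
\begin{proof}
Choose $r\ge3$ such that $Z$ is defined by patterns on $B_r$. Suppose
that each pattern of $y$ on a box of radius $(A+2)(r+1)$ occurs in
some drawing. Then $y$ has a mark $o$. The maps $\tau_1,\tau_2$ are
commuting permutations of the marks of $y$, since this is checked
within distance $2(A+1)$ of each mark. Put
$P(v)=\tau_1^{-v_1}\tau_2^{-v_2}(o)$ and $z_v=y_{P(v)}$. By
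\eqref{eq:lip}, every pattern of $z$ on a translate of $B_r$ occurs
in $Z$. So $z\in Z$, and $P$ is a position map for $z$.

Any mark $p$ of $y$ is within distance $A$ of some $P(v)$. Near
$P(v)$ the configuration $y$ agrees with a drawing, so \eqref{eq:lip}
gives $p=P(v')$ with $|v'-v|\le1$. Thus $y$ is the drawing of
$(z,P)$, and $Y$ is an SFT.

The pattern of $y\in Y$ on $B_M$ is determined by a mark in $B_A$ and
by the reading from that mark on $B_{(M+A)/(A-2)}$. This gives the
entropy bound.
\end{proof}

This proves part (1) of Proposition \ref{prop:main}. We will use two
kinds of finite changes of a drawing:
\begin{itemize}
\item[(a)] Replace $\varepsilon_Q$ by $\varepsilon_Q+u$ for one cell
$Q$, provided the result is in $\{0,1\}^2$, and replace $P$ by
$P+u1_Q$. The latter is a position map for the new point of $Z$.
\item[(b)] If the grid is good, add a finitely supported element of
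$\mathcal K$, and keep $P$.
\end{itemize}
In both cases the old and the new drawing are $\T$-equivalent.

\section{\label{sec:unique}$\T$-invariant measures of $Y$}

Let $\nu$ be any Gibbs measure on $Y$. The main step is to show that
$\nu$ cannot remember the position of the grid.

\begin{lem}\label{lem:invariant}
The measure $\nu$ is shift-invariant.
\end{lem}
\begin{proof}
Let $E\subset Y$ be a non-empty cylinder over $B_M$, with $M\ge A$.
Its pattern has a mark; fix one, $o$. For $t\in\ZZ$, let $E_t$ be the
cylinder given by the same pattern translated by $te_1$. We read the
points of $E_t$ from the mark $o+te_1$. By \eqref{eq:lip}, whether a
point with a mark at $o+te_1$ belongs to $E_t$ depends only on its
reading on $B_M$, and this condition is the same for all $t$.

Call a level $k$ \emph{free} if $B_{M+1}$ lies in one cell of level
$k$ of the reading. The label of that cell is then not displayed in
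$B_M$. Each row and each column is a cut of at most one level. So in
every grid, good or not, all but finitely many levels are free. Let
$Q_1,\ldots,Q_n$ be the cells containing $0$ at the first $n$ free
levels. Let $u\in\{0,1\}^n$ list the first coordinates of
$\varepsilon_{Q_1},\ldots,\varepsilon_{Q_n}$, and let $S_n$ be the
sum of the entries of $u$. For a given word $u$, write $E_t[u]$ for
the corresponding subset of $E_t$.

Suppose the sum of $u'$ exceeds the sum of $u$ by $t$. Changing $u$
to $u'$ by moves of type (a) translates $P(0)$ by $te_1$. It changes
neither the grid nor the reading on $B_M$. This is a holonomy from
$E[u]$ onto $E_t[u']$, whose inverse is the opposite change. So
$\nu(E[u])=\nu(E_t[u'])$. Summing over words, we get
\begin{equation}\label{eq:binom}
1\ge\nu(E_t)\ge\int_E\binom{n}{S_n+t}\binom{n}{S_n}^{-1}d\nu,
\end{equation}
where a binomial coefficient outside its range is $0$.

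Fix $0<\delta<\frac12$ and $t\ge1$. For large $n$, the integrand is
at least $(1+\delta)^t$ wherever $S_n\le(\frac12-\delta)n$. Therefore
$$\limsup_{n\to\infty}
\nu\big(E\cap\{S_n\le(\tfrac12-\delta)n\}\big)\le(1+\delta)^{-t}.$$
Since $t$ is arbitrary, the limit is $0$. Negative values of $t$ give
the same for $S_n\ge(\frac12+\delta)n$. Thus $S_n/n\to\frac12$ in
measure on $E$.

For $t=\pm1$ the integrand in \eqref{eq:binom} now tends to $1$ in
measure, so $\nu(E_{\pm1})\ge\nu(E)$. The cylinders under
consideration are the atoms of a finite partition of $Y$, and so are
their translates. Hence all these inequalities are equalities, and
$\nu$ is invariant under $T^{e_1}$. The second coordinates of the
$\varepsilon$-labels give invariance under $T^{e_2}$ in the same way.
\end{proof}

For $o\in\ZZ^2$, define a finite measure $\nu_o$ on $Z$ by
$$\nu_o(F)=\nu\{y:\ o\text{ is a mark of }y,
\text{ and the reading from }o\text{ is in }F\}.$$
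By Lemma \ref{lem:invariant}, $\nu_o=\nu_0$ for all $o$.

Over a good grid, the fiber of $Z$ is the compact group
$$\mathcal H=\Big(\prod_Q(\ZZ/2\ZZ)^2\Big)\times\mathcal K,$$
whose first factor records the $\varepsilon$-labels.

\begin{lem}\label{lem:palm}
Under $\nu_0$, the distribution of the grid is a multiple of the
unique shift-invariant probability measure on $X$. Given the grid,
the labels and the scenery have the Haar distribution on
$\mathcal H$.
\end{lem}
\begin{proof}
Let $F\subset Z$ be a Borel set on which $P(e_i)-P(0)$ has a constant
value $o$. A point of $Y$ has a mark at $0$ with reading in $F$ if
and only if it has a mark at $o$ with reading in $T^{e_i}F$. So
$$\nu_0(F)=\nu_o(T^{e_i}F)=\nu_0(T^{e_i}F).$$
Finitely many such sets partition $Z$, so $\nu_0$ is shift-invariant.
The first claim follows. In particular $\nu_0$-almost every grid is
good.

Fix a level $k$ and a site $v$, and let $Q$ be the cell of level $k$
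containing $v$. Consider the Borel bijection of $Z$ which flips one
coordinate of $\varepsilon_Q$. Split $Z$ into finitely many pieces,
according to the value of $\varepsilon_Q$ and to whether $0\in Q$. On
each piece, the move (a) is a holonomy which takes a mark at $0$ to a
mark at one fixed site $o$. Since $\nu_o=\nu_0$, the flip preserves
$\nu_0$. Similarly, by the move (b), $\nu_0$ is preserved by adding
$\kappa_{R,t}$, where $R$ is the core of $Q$.

These are countably many transformations, and they do not change the
grid. So for almost every grid, the conditional measure on
$\mathcal H$ is invariant under all the corresponding translations.
By the proof of Lemma \ref{lem:dense}(1), these generate a dense
subgroup. The conditional measure is therefore the Haar measure.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}(2)]
Lemma \ref{lem:palm} determines $\nu_0$ up to a scalar. Every
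non-empty cylinder over $B_M$, $M\ge A$, has a mark. Its
$\nu$-measure is thus the $\nu_0$-measure of a subset of $Z$ which
does not depend on $\nu$. So $\nu$ is determined up to a scalar, and
it is a probability measure. A Gibbs measure exists because $Y$ is a
non-empty SFT.
\end{proof}

\section{\label{sec:info}Failure of the Bernoulli property}

Let $y$ be distributed according to the Gibbs measure $\mu$. Read it
from its lexicographically first mark in $B_A$, obtaining $z$ and
$P=(P_1,P_2)$. By the \emph{geometry} we mean the grid, the
$\varepsilon$-labels and $P$. The choice of the mark depends only on
the geometry. So by Lemma \ref{lem:palm} the grid is almost surely
good, and given the geometry, $(\eta,g)$ has the Haar distribution on
$\mathcal K$.

Let $n\ge3$ and $N=An$. Let $\xi(y)$ be the pattern of $y$ on
$\{0\}\times[0,A]$. Then $\xi_{L_N}$ and $\xi_{L_N'}$ are the
patterns of $y$ on the strips
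$$F=[-4N,4N]\times[0,A],\qquad F'=F+(0,N).$$
We will read the same $n$ columns of $z$ in both strips. In this
section, constants in $O(\cdot)$ may depend on $A$ and $m$.

For $t\in\{0,N\}$ and $0\le i<n$, let $j_t(i)$ be the least $j$ with
$P_2(i,j)\ge t$. A vertical step increases $P_2$ by between $A-1$ and
$A+1$, and a horizontal step changes it by at most $1$. Hence
$$t\le P_2(i,j_t(i))\le t+A,\qquad |j_t(i+1)-j_t(i)|\le1.$$
Also $|j_t(0)|\le A(n+2)/(A-1)\le2n$. So the two \emph{paths}
$\{(i,j_t(i)):0\le i<n\}$ lie in $D=B_{3n}$. By \eqref{eq:lip},
$|P_1|\le A+3n(A+2)\le4N$ on $D$. Thus $P$ maps the lower path into
$F$ and the upper path into $F'$. Let $b,b'\in G^n$ be the sceneries
along the two paths.

Let $\Gamma$ be the following function of the geometry. It records
the $2n$ sites of the paths and their images under $P$. It also
records the traces on $D$ of the cores which meet $D$ without
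containing it, together with the inclusions among these cores. Let
$\mathcal N$ be the family of cores which contain some, but not all,
of the sites of the two paths.

\begin{lem}\label{lem:count}
We have $H(\Gamma)\le2n\log75+O(\log n)$, and always
$|\mathcal N|\le n/2+O(\log n)$.
\end{lem}
\begin{proof}
Let $K$ be least with $5^K>6n+1$. The cores of level less than $K$
are determined by $\omega\bmod5^K$, which has $O(n^2)$ values.

At most one column and one row of $D$ have a $5$-adic coordinate
divisible by $5^K$. A core of level $k\ge K$ which meets $D$ without
containing it has a side along this column or this row, and $k$ is
then the value of $\lambda$ on that line. At most one core of each
such level meets $D$. So there are at most two of these large cores.
Given $\omega\bmod 5^K$, their traces and inclusions have a bounded
number of possibilities.

The first site of a path and its image have polynomially many
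possible values. Each further step is $(1,\theta)$ with
$\theta\in\{-1,0,1\}$, and its image differs from $A(1,\theta)$ by a
vector in $B_2$. This gives at most $3\cdot25$ possibilities for each
step, and the bound on $H(\Gamma)$ follows.

The cores of level $k$ have side $5^k$ and repeat with period
$5^{k+1}$. A path meets at most $n/5^{k+1}+2$ of their column
intervals. Over one such interval its height varies by less than
$5^k$, so it meets at most one core there. Therefore
$$|\mathcal N|\le2+2\sum_{k<K}\Big(\frac{n}{5^{k+1}}+2\Big)
\le\frac n2+4K+2.\qedhere$$
\end{proof}

\begin{lem}\label{lem:shared}
$I(b;b'\mid\Gamma)\ge\big(n/2-O(\log n)\big)\log m$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:dense}(2), each of $b$ and $b'$ is uniform on $G^n$
given the geometry. Hence
$$H(b\mid\Gamma)=H(b'\mid\Gamma)=n\log m.$$

Let $R_*$ be the smallest core which contains both paths. For
$R\in\mathcal N$, put $I'_R=I_R\cap[0,n)$ and
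$t_R=s_R(\min I'_R-1)$, with the convention of Lemma
\ref{lem:scenery}. The core $R^+$ belongs to $\mathcal N\cup\{R_*\}$.
By \eqref{eq:diff}, the word $s_R$ on $I'_R$ is determined by $t_R$
and by $s_{R^+}$ on $I'_R$. The smallest core containing a given site
of either path also belongs to $\mathcal N\cup\{R_*\}$.

The intervals $I'_R$, the map $R\mapsto R^+$ on $\mathcal N$, and the
smallest core of each site of the paths are all specified by
$\Gamma$. So for a given value of $\Gamma$, the pair $(b,b')$ is a
function of $s_{R_*}|_{[0,n)}$ and $(t_R)_{R\in\mathcal N}$. It
therefore takes at most $m^{n+|\mathcal N|}$ values. By Lemma
\ref{lem:count},
$$H(b,b'\mid\Gamma)\le\big(3n/2+O(\log n)\big)\log m,$$
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}(3)]
Given $\Gamma$, the word $b$ is a function of $y_F$, and $b'$ is a
function of $y_{F'}$. Conditioning on $\Gamma$ increases mutual
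information by at most $H(\Gamma)$. By Lemmas \ref{lem:count} and
\ref{lem:shared},
$$I(y_F;y_{F'})\ge I(b;b'\mid\Gamma)-H(\Gamma)
\ge n\left(\tfrac12\log m-2\log75\right)-O(\log n).$$
Divide by $N=An$ and let $n\to\infty$.
\end{proof}

This completes the proofs of Theorems \ref{thm:main} and
\ref{thm:family}.

\medskip

\textbf{Remark}: The hard constraints are used throughout. The
subshift $Y$ has no periodic points, since a period of a drawing
would give a period of its grid. A strongly irreducible $\ZZ^2$ SFT
does have periodic points \cite{lightwood}, so $Y$ is not strongly
irreducible. Our argument does not decide whether uniqueness of the
Gibbs measure implies the Bernoulli property for strongly irreducible
SFTs, or for Markov random fields with strictly positive conditional
probabilities.

\end{document}
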